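# Clustering Gaussian mixtures with arbitrary centers at the low-degree threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a polynomial-time algorithm that clusters $n$ observations from any balanced mixture of $K$ isotropic Gaussians in $\mathbb R^d$, once the separation exceeds an explicit threshold $\Delta_*(n,K,d)$ by a polylogarithmic factor. The result holds for all $n,K,d$ and all configurations of centers. When $n$, $K$ and $d$ are polynomially related, low-degree polynomials fail below the same threshold, up to polylogarithmic factors. As special cases we prove two conjectures of Carpentier and Verzelen: their formula for the threshold when $d\ge K$, and the sufficiency of $K^3d$ observations at small separation.

## 1. Results

Let $Y_1,\dots,Y_n$ be i.i.d. from $\sum_k w_k\,\mathcal N(\mu_k,I_d)$, with hidden labels $k(1),\dots,k(n)$. We assume only that
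$$w_k\ge 1/K\quad\text{for all }k,\qquad \|\mu_k-\mu_l\|\ge\Delta\quad\text{for all }k\ne l .$$
Here $K,d\ge2$ and $n\ge3$ are integers. How large must $\Delta$ be for the partition to be recoverable in polynomial time?

Put
$$L=\lceil\log_2 n\rceil,\qquad \xi=\min\{1,K^2/n\},\qquad m=\min\{t\in\mathbb N:\ d^t\ge K\},$$
and define $\Delta_*=\Delta_*(n,K,d)$ by
$$\Delta_*^4=\max\Big\{1,\ \ d\,\xi^{1/m},\ \ K^{1/m}\xi^{1/(m+1)}\Big\}.\tag{1}$$
Equivalently, with $K^{1/0}=\infty$,
$$\Delta_*^4=\sup_{t=1,2,\dots}\ \min\{d,K^{1/(t-1)}\}\,\xi^{1/t}.\tag{2}$$
Indeed, the terms of (2) with $t\le m$ are nondecreasing in $t$. The others equal $(K^{t/(t-1)}\xi)^{1/t}$, whose base decreases with $t$, and they tend to $1$.

**Theorem 1.** There are an absolute constant $C$ and a randomized algorithm, taking $K$ and the data as input and running in time $(nd)^C$, with the following property. If $\Delta\ge L^C\Delta_*$, it recovers the partition exactly with probability at least $1-1/n$.

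Running time is measured in the usual real-arithmetic model, with Gaussian sampling and eigendecompositions. Theorem 1 also holds for deterministic labels with groups of size of order $n/K$ (see the end of Section 7).

**Theorem 2.** There is an absolute constant $C$ such that the following holds. Let $K$ be even, let $D\ge\max\{2,\log K\}$ be an integer with $K\ge D^{Cm^2}$, and let $1\le\Delta\le D^{-C}\Delta_*$. There is a prior on equally weighted mixtures of $K$ Gaussians in $\mathbb R^d$, $\Delta$-separated with probability at least $1-K^{-10}$, under which every polynomial $P$ of degree at most $D$ satisfies
$$\mathbb E\,(P(Y)-x)^2\ge(1-34/K)\,\mathbb E x^2,\qquad x=\mathbf 1\{\mu_{k(1)}=\pm\mu_{k(2)}\}.$$

So low-degree polynomials estimate $x$ essentially no better than the constant $0$, whereas an exact clustering algorithm determines $x$ (Section 8). Theorem 1 is our contribution. Theorem 2 follows from the lower bounds of [CV3, EGV2] by optimizing the dimension in which the centers are drawn.

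**Corollary 3.** Polynomial-time clustering is possible for arbitrary centers in each of the following cases.

(a) $d\ge K$ and
$$\Delta^2\ge L^{2C}\Big[1+\min\Big\{\sqrt d,\ \sqrt{dK^2/n}+K/n^{1/4}\Big\}\Big].$$

(b) $\Delta\ge L^C$ and $n\ge K^2\max\{d^m,K^{1+1/m}\}$. In particular, $n\ge K^3d$ suffices.

*Proof.* In (a), $m=1$. In (b), $\Delta_*=1$, and both $d^m$ and $K^{1+1/m}$ are at most $Kd$. ∎

Part (a) is Conjecture 1 of [CV1]. Part (b) proves the conjecture of [CV3, §3.5], with a polylogarithmic separation in place of a subpolynomial one. Together, the theorems answer both general questions of [CV3, §1.2] for worst-case centers, in the low-degree sense.

The last term of (1) shows that the hardest centers need not fill the space. For $K=d^{1.9}$, the sample size at polylogarithmic separation is $K^{7/2}=K^2d^{2.85}$. The full-dimensional priors of [CV3] give only the lower bound $K^2d^2$.

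**Limitations.** A low-degree bound is evidence of computational hardness, not a proof of it. For $D$ polylogarithmic in $K$, Theorem 2 covers $\log d\gg\sqrt{\log K\log\log K}$. For smaller $d$ we claim no lower bound, but there $\Delta_*\le d^{1/4}=K^{o(1)}$. We have not optimized $C$.

## 2. Previous work and method

Without computational constraints, clustering is possible once $\Delta^2\gtrsim\log K+\sqrt{dK\log K/n}$ [RV, EGV1]. The previous computational results are of three kinds.

- **Distances and spectral methods** [VW, EGV2] need $\Delta^2\gtrsim\min\{\sqrt d,\ \sqrt K+\sqrt{dK^2/n}\}$, up to logarithms. This matches the low-degree bound of [EGV2] for $n\le dK$, but it never goes below $\sqrt{\min\{d,K\}}$.
- **High-order moments** reach $\Delta=K^\gamma$ at a cost whose exponent grows as $\gamma\to0$ [DKS, HL, KSS]. Liu and Li [LL] reach $\Delta=(\log K)^{1/2+c}$ with a large polynomial number of observations. Diakonikolas and Kane [DK2] reach $O(\sqrt{\log K})$ when all distances are comparable. Do and Dao [DD] compute, at polynomial cost, a list of points within $O(\sqrt{\log(dK)})$ of every center. These works do not match the sample size to a lower bound.
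- **Carpentier and Verzelen** prove low-degree lower bounds for orthogonal [CV1], BCH-code [CV2] and Gaussian [CV3] centers. Their matching upper bounds [CV1, CV3] apply only to the corresponding priors.

We use the iterated projections of [LL]. One maintains a subspace of dimension about $K$ close to all the tensors $\mu_k^{\otimes t}$, and finds the next one by principal component analysis (PCA) inside its tensor product with $\mathbb R^d$. Reaching (1) takes three further ingredients.

1. The usual error bound for PCA involves $\|\Sigma\|\operatorname{tr}\Sigma$, where $\Sigma$ is the second moment of the features. This loses powers of $\Delta$. Section 4 replaces it by $\|\Sigma\|_F^2$.
2. The search space has dimension $Kd$, and we can afford only $K^{1+1/m}$. Section 5 builds one fixed constraint that gives this reduction at every order, so that errors add rather than multiply.
3. Taking differences of observations, as in [LL, DK2], creates $K^2$ components. Instead we extract directions directly from the subspace (Section 6), and use them to shrink a polytope around one center (Section 7).

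Recursion over scales appears in [LL]. Selecting observations with one Gaussian view and estimating with another appears in [DD].

## 3. Conventions and reductions

Write $H=\mathbb R^d$, and $P_V$ for the orthogonal projector onto $V$. For matrices, $\|\cdot\|$ is the operator norm. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability at most $n^{O(1)}e^{-\Omega(L^2)}$. We intersect polynomially many such events without comment. *Fresh* data have not been used before, and we always condition on the past.

We may take $\Delta=L^C\Delta_*$, so that $\Delta$ is known. It suffices to decide w.o.p. whether two given observations $Y,Y'$ have the same label, using the others as training data.

**Views.** Let $Y\sim\mathcal N(\mu,\sigma^2I)$, and draw independent $G_1,\dots,G_q\sim\mathcal N(0,q\sigma^2I)$ with average $\bar G$. Computing covariances shows that the vectors $Y+G_i-\bar G$ are i.i.d. $\mathcal N(\mu,q\sigma^2I)$. We call them $q$ *views* of $Y$. In a mixture, views are independent given the label.

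**Reduction.** We claim that we may assume that $n$ exceeds any fixed absolute constant and that
$$K^2\le nL^{-50m},\qquad d^m\le nL^{-50m},\qquad \Delta\ge L^{50}\Delta_*.\tag{3}$$

By Gaussian and chi-square tail bounds, comparing $\|Y-Y'\|^2-2d$ with $\Delta^2/2$ classifies all pairs correctly with probability $1-1/n$, once $\Delta^2$ exceeds a constant times $\sqrt{d\log n}+\log n$. Since $\Delta_*^4\ge d\xi^{1/m}$, for large $C$ this settles the cases where $n$ is bounded or $n<K^2L^{100m}$.

Assume then that $n\ge K^2L^{100m}$. If $m\ge2$, then $d^m\le d^{2(m-1)}<K^2$ and (3) holds. The only remaining case is $m=1$ and $d>nL^{-50}$.

In that case, set aside $d'=\lfloor nL^{-50}\rfloor\ge K^2L^{50}$ training observations and project all other observations onto their span. W.o.p. each group has at least $d'/(2K)$ of the observations set aside. For $v=\mu_k-\mu_l$, the span contains the difference of the two empirical means. Given the labels, this difference is $v+z$ with $z\sim\mathcal N(0,s^2I_d)$ and $s^2\le4K/d'\le1$. W.o.p. $|\langle z,v\rangle|\le\|v\|^2/2$ and $\|z\|\le4\sqrt{Kd/d'}$. The projection of $v$ therefore has norm at least
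$$\frac{\langle v,v+z\rangle}{\|v+z\|}\ge\min\Big\{\frac\Delta4,\ \frac{\Delta^2}{16}\sqrt{\frac{d'}{Kd}}\Big\}\ge L^{50}\sqrt K .$$
The last step uses $\Delta^2\ge L^{2C}K\sqrt{d/n}\ge L^{2C-26}K\sqrt{d/d'}$ and $C\ge64$. Since $K\le d'\le n$, we still have $m=1$, and $\Delta_*(n,K,d')\le\sqrt K$. So the projected problem satisfies (3).

Until Section 8 we assume (3) and that $n$ is large. In particular $d\le n$ and $m\le L$. Fix
$$\varepsilon=L^{-2},\qquad\delta=\varepsilon^m,\qquad r=4KL,\qquad T=2L .$$

## 4. PCA at the Frobenius rate

We use the matrix Bernstein inequality [Tr, Theorem 1.6]. Let $Z_i$ be independent centered $p\times p$ matrices with $\|Z_i\|\le\rho$, such that $\sum\mathbb EZ_iZ_i^\top$ and $\sum\mathbb EZ_i^\top Z_i$ have norm at most $v$. Then
$$\Pr\Big[\Big\|\sum Z_i\Big\|\ge y\Big]\le2p\exp\Big(-\frac{y^2}{2v+2\rho y/3}\Big).$$

Here is the consequence we need. Let $(x_i,x_i')$, $i\le b$, be i.i.d. pairs of vectors in $\mathbb R^p$, where $p\le n$ and $b\ge pL^2$. Suppose both vectors have squared norm at most $sp$ and second moment matrix at most $sI$. Taking $\rho=2sp$ and $v=bs^2p$ shows that w.o.p.
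$$\Big\|\frac1b\sum_i x_ix_i'^\top-\mathbb E\,x_1x_1'^\top\Big\|\le3sL\sqrt{p/b}.\tag{4}$$

**Lemma 4.** Let $W$ be a Euclidean space of dimension $M\le n$. Let a label $k$ take at most $K+1$ values, with arbitrary probabilities $w_k$. Given $k$, let $\phi,\phi'\in W$ be i.i.d., with mean $z_k$ and second moment $\Sigma_k=\mathbb E[\phi\phi^\top\mid k]$. Assume that $\|\Sigma_k\|\le2$ and $\|\Sigma_k\|_F^2\le F$ for all $k$, where $F$ is known.

From at most $L^{12}(M+K^2F\delta^{-8})$ independent copies of $(\phi,\phi')$, one can compute in polynomial time a subspace $V\subseteq W$ of dimension at most $r$ such that, w.o.p., $\operatorname{dist}(z_k,V)\le\delta$ whenever $w_k\ge1/K$.

*Proof.* We repeatedly run PCA on the less noisy half of the remaining space. Put $\gamma=\delta/L$ and $b=\lceil L^2(36M+3600K^2F\gamma^{-8})\rceil$. Start with $U=W$, and perform the following round while $p=\dim U\ge1$.

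*Truncation.* Let $\tau=2\sqrt{pF}/\gamma^2$ and $\psi=P_U\phi\,\mathbf 1\{\|P_U\phi\|^2\le\tau\}$, and define $\psi'$ likewise. We have $\operatorname{tr}(P_U\Sigma_k)\le\sqrt{pF}$, so given any label, truncation occurs with probability at most $\gamma^2/2$. By Cauchy–Schwarz in each direction, $\tilde z_k=\mathbb E[\psi\mid k]$ satisfies
$$\|\tilde z_k-P_Uz_k\|\le\gamma.\tag{5}$$

*Choosing the half.* Let $\Sigma=\mathbb E\psi\psi^\top$, and let $\hat\Sigma$ be its empirical version on $b$ fresh copies. Apply (4) with $s=1$ to $x=x'=(\Sigma+\frac\tau pI)^{-1/2}\psi$. The deviation is at most $1/2$, which gives $\Sigma\preceq2\hat\Sigma+\frac\tau pI$.

Let $U'$ be spanned by the top $\lfloor p/2\rfloor$ eigenvectors of $\hat\Sigma$, and let $E$ be its orthogonal complement in $U$. Since $\operatorname{tr}\hat\Sigma\le\tau$, the eigenvalues of $\hat\Sigma$ on $E$ are at most $2\tau/p$. Hence $\|P_E\Sigma P_E\|\le5\tau/p$.

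*PCA on $E$.* The matrix
$$G=\mathbb E\,(P_E\psi)(P_E\psi')^\top=\sum_kw_k(P_E\tilde z_k)(P_E\tilde z_k)^\top$$
has rank at most $K+1$. Let $\hat G$ be its symmetrized empirical version on $b$ fresh copies. By (4) with $s=5\tau/p$,
$$\|\hat G-G\|\le30L\gamma^{-2}\sqrt{F/b}\le\gamma^2/(2K).$$
Let $V_E$ be spanned by the top $K+1$ eigenvectors of $\hat G$ in $E$, or let $V_E=E$ if $\dim E\le K+1$. For a unit vector $y\in E$ orthogonal to $V_E$, Weyl's inequality gives $y^\top\hat Gy\le\gamma^2/(2K)$. Therefore $w_k\langle y,\tilde z_k\rangle^2\le y^\top Gy\le\gamma^2/K$. With (5), this gives $\operatorname{dist}(P_Ez_k,V_E)\le2\gamma$ whenever $w_k\ge1/K$. Now replace $U$ by $U'$.

There are at most $2L$ rounds, and the spaces $E$ form an orthogonal decomposition of $W$. So $V=\bigoplus_EV_E$ has dimension at most $2L(K+1)\le r$, and the error is at most $2\gamma\sqrt{2L}\le\delta$. We used at most $4Lb$ copies, which is within the stated bound for large $n$. ∎

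## 5. A reusable constraint on one tensor factor

For an operator $O$ on $E\otimes H$, its partial trace over the last factor is
$$\operatorname{Tr}_HO=\sum_{i\le d}(I\otimes e_i)^\top O\,(I\otimes e_i).$$
This map preserves the trace and the order $\preceq$, and $\operatorname{tr}[(P\otimes I)O]=\operatorname{tr}[P\operatorname{Tr}_HO]$.

For an operator $B$ and $s>0$, let $[B]_s$ be the span of the left singular vectors of $B$ with singular value at least $s$. It lies in the range of $B$, and
$$P_{[B]_s}\preceq s^{-2}BB^\top,\qquad\operatorname{dist}(By,[B]_s)\le s\|y\|\quad\text{for all }y.\tag{6}$$

Consider a tree of depth $m$ with $r$ leaves. Every path from the root to a leaf has a step that keeps at least a fraction $r^{-1/m}$ of the remaining leaves, and a node has at most $r^{1/m}$ such children. The next lemma is a version of this fact for subspaces. A related induction appears in [DK1].

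**Lemma 5.** Given $V\subseteq H^{\otimes m}$ of dimension at most $r$, one can compute subspaces $\mathcal A_j\subseteq H^{\otimes(j-1)}$ and $U_j\subseteq\mathcal A_j\otimes H$, for $j=1,\dots,m$, with the following properties.

(i) $\operatorname{Tr}_HP_{U_j}\preceq r^{1/m}\delta^{-2}I$.

(ii) If $\|\nu\|\le1$ and $\operatorname{dist}(\nu^{\otimes m},V)\le\delta$, then for some $j$ the vector $a=P_{\mathcal A_j}\nu^{\otimes(j-1)}$ satisfies
$$\|a\|\ge\varepsilon^{m-1},\qquad\operatorname{dist}(a\otimes\nu,U_j)\le2\varepsilon\|a\|.$$

Here $H^{\otimes0}=\mathbb R$ and $\nu^{\otimes 0}=1$.

*Proof.* Put $g=r^{1/m}$ and $V_m=V$. For $j=m,\dots,1$, let $V_{j-1}\subseteq H^{\otimes(j-1)}$ be spanned by the eigenvectors of $\operatorname{Tr}_HP_{V_j}$ with eigenvalue greater than $g$. Taking traces gives $\dim V_{j-1}\le(\dim V_j)/g$, so $\dim V_j\le g^j$. In particular $\operatorname{Tr}_HP_{V_1}=\dim V_1\le g$, and hence $V_0=\{0\}$.

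Define
$$\mathcal A_j=V_{j-1}^\perp,\qquad B_j=(P_{\mathcal A_j}\otimes I)P_{V_j},\qquad U_j=[B_j]_\delta .$$
Then $\operatorname{Tr}_H(B_jB_j^\top)=P_{\mathcal A_j}(\operatorname{Tr}_HP_{V_j})P_{\mathcal A_j}\preceq gI$, and (6) gives (i).

For (ii), let $\rho_j=\operatorname{dist}(\nu^{\otimes j},V_j)$, so that $\rho_0=1$ and $\rho_m\le\varepsilon^m$. Take the least $j\ge1$ with $\rho_j\le\varepsilon^j$. Then $\|a\|=\rho_{j-1}\ge\varepsilon^{j-1}\ge\varepsilon^{m-1}$, and
$$\|a\otimes\nu-B_j\nu^{\otimes j}\|=\|(P_{\mathcal A_j}\otimes I)(I-P_{V_j})\nu^{\otimes j}\|\le\varepsilon^j\le\varepsilon\|a\|.$$
Finally, (6) gives $\operatorname{dist}(B_j\nu^{\otimes j},U_j)\le\delta\le\varepsilon\|a\|$. ∎

## 6. Finding the directions of the outermost centers

We first show how to turn a subspace of tensors into directions in $H$.

**Lemma 6.** Let $S\subseteq H^{\otimes\ell}$ have dimension at most $r$, where $2L\le\ell\le3L$. Let $\|\nu\|\le1$ and $\|P_S\nu^{\otimes\ell}\|\ge\delta$. Let $X_1,\dots,X_\ell$ be i.i.d. $\mathcal N(\nu,\eta I)$, with $\eta\le L^{-2}$. Define positive semidefinite $d\times d$ matrices $A_1,\dots,A_\ell$ by
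$$y^\top A_iy=\operatorname{tr}\Big[P_S\big(X_1X_1^\top\otimes\dots\otimes X_{i-1}X_{i-1}^\top\otimes yy^\top\otimes I^{\otimes(\ell-i)}\big)\Big].$$
With probability at least $\delta^2/8$, there is an $i$ such that every orthonormal eigenbasis of $A_i$ contains a vector $u$ with $|\langle u,\nu\rangle|>1/2$.

*Proof.* Put $f_0=\dim S$ and $f_i=X_i^\top A_iX_i$. Then $\operatorname{tr}A_i=f_{i-1}$ and $f_\ell=\|P_S(X_1\otimes\dots\otimes X_\ell)\|^2$. Let $\mathcal E_i$ be the event $\nu^\top A_i\nu\le\frac14\operatorname{tr}A_i$, and let $\mathcal E=\bigcap_i\mathcal E_i$. If $\mathcal E_i$ fails, expanding in an eigenbasis of $A_i$ gives the conclusion. So it suffices to bound $\Pr(\mathcal E^c)$ from below.

The event $\mathcal E_i$ depends only on $X_1,\dots,X_{i-1}$. On this event,
$$\mathbb E[f_i\mid X_1,\dots,X_{i-1}]=\nu^\top A_i\nu+\eta f_{i-1}\le f_{i-1}/2.$$
By induction, $\mathbb E[f_\ell\mathbf 1_{\mathcal E}]\le r2^{-\ell}\le1/n\le\delta^2/4$, where we used (3).

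Let $v$ be the unit vector in the direction of $P_S\nu^{\otimes\ell}$, and let $Z=\langle v,X_1\otimes\dots\otimes X_\ell\rangle$. Then $Z^2\le f_\ell$, $\mathbb EZ\ge\delta$ and $\mathbb EZ^2\le(1+\eta)^\ell\le2$. By Cauchy–Schwarz,
$$\delta\le\mathbb E[Z\mathbf 1_{\mathcal E}]+\mathbb E[Z\mathbf 1_{\mathcal E^c}]\le\delta/2+\sqrt{2\Pr(\mathcal E^c)}.\qquad∎$$

**Proposition 7.** Consider a mixture of at most $K+1$ Gaussians $\mathcal N(\nu_k,\sigma^2I_d)$, with arbitrary weights, with $\|\nu_k\|\le1$, and with known $\sigma^2\le8/\Delta^2$. Call a center *heavy* if its weight is at least $1/K$.

From $\lfloor n/L^4\rfloor$ observations, one can compute in polynomial time a list $\mathcal L$ of at most $n^2$ unit vectors with the following property. W.o.p., for every heavy center $\nu$ with $\|\nu\|\ge1-\frac1{4L}$, some $u\in\mathcal L$ satisfies $\langle u,\nu\rangle>1/2$.

*Proof.* Split each observation into $6L$ views $X_1,X_2,\dots$, of variance $\eta=6L\sigma^2$. By (3), $\eta\le L^{-2}$ and
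$$\zeta:=3L\eta^2\le L^{-50}\Delta_*^{-4}.$$

**Step 1: the cost of one PCA.** Let $W\subseteq H^{\otimes\ell}$, with $\ell\le3L$ and $M=\dim W$. Call $W$ *admissible* if
$$\ell=m\qquad\text{or}\qquad M\le L^{11m}K^{1+1/m}.$$
In both cases $M\le nL^{-39m}$, by (3).

Let $\phi=P_W(X_1\otimes\dots\otimes X_\ell)$, and form $\phi'$ in the same way from the next $\ell$ views. Given the center $\nu$, the vector $\phi$ has mean $P_W\nu^{\otimes\ell}$ and second moment
$$\Sigma=P_W(\nu\nu^\top+\eta I)^{\otimes\ell}P_W .$$
Thus $\|\Sigma\|\le(1+\eta)^\ell\le2$. Also $(\nu\nu^\top+\eta I)^2\preceq(1+2\eta)\nu\nu^\top+\eta^2I$, so
$$\|\Sigma\|_F^2\le\operatorname{tr}\Big[P_W\big((1+2\eta)\nu\nu^\top+\eta^2I\big)^{\otimes\ell}\Big]\le2\sum_{i=0}^\ell\zeta^i\min\{d^i,M\}.\tag{7}$$
For the last inequality, expand the tensor power and use $(1+2\eta)^\ell\le2$. There are at most $(3L)^i$ products of $i$ factors $I$ and $\ell-i$ factors $\nu\nu^\top$. Each is positive semidefinite, with trace at most $d^i$ and norm at most $1$.

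We now use the definition (1) of $\Delta_*$, together with (3). For $i\le m$,
$$(\zeta d)^i\le\max\{1,(\zeta d)^m\}\le L^{-50m}n/K^2 .$$
Terms with $i>m$ occur only in the second case of admissibility, and then
$$\zeta^iM\le L^{11m}\zeta^{m+1}K^{1+1/m}\le L^{-39m}n/K^2 .$$
So (7) is at most $F:=L^{-37m}n/K^2$.

Lemma 4 now gives a subspace $\mathrm{PCA}(W)\subseteq W$ of dimension at most $r$ such that, w.o.p.,
$$\operatorname{dist}\big(P_W\nu^{\otimes\ell},\mathrm{PCA}(W)\big)\le\delta\quad\text{for every heavy }\nu.\tag{8}$$
It uses at most $L^{12}(L^{-39m}+L^{-21m})n\le2nL^{-9}$ fresh observations.

**Step 2: building the subspaces.** Compute $V=\mathrm{PCA}(H^{\otimes m})$ and apply Lemma 5. For each $j\le m$, write $\mathcal A=\mathcal A_j$ and $U=U_j$. We construct subspaces $S_t\subseteq\mathcal A\otimes H^{\otimes t}$ of dimension at most $r$, for $t=0,\dots,T$.

Start with $S_0=\mathcal A$, whose dimension is at most $d^{m-1}<K$. Given $S_t$, let $\Pi$ be the projector on $\mathcal A\otimes H^{\otimes t}\otimes H$ that acts as $P_U$ on the factor $\mathcal A$ together with the last factor $H$, and as the identity on the middle factors. Put
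$$B=(P_{S_t}\otimes I)\Pi,\qquad W=[B]_\varepsilon\subseteq S_t\otimes H,\qquad S_{t+1}=\mathrm{PCA}(W).$$
By Lemma 5(i),
$$\|B\|_F^2=\operatorname{tr}\big[P_{S_t}\big((\operatorname{Tr}_HP_U)\otimes I^{\otimes t}\big)\big]\le r^{1+1/m}\delta^{-2}.$$
Hence, by (6), $\dim W\le r^{1+1/m}\delta^{-2}\varepsilon^{-2}\le L^{11m}K^{1+1/m}$. The tensors in $W$ have order $j+t\le3L$, so $W$ is admissible.

**Step 3: the errors add.** Fix a heavy center $\nu$. By (8), Lemma 5(ii) applies to $\nu$. Take the $j$ and $a$ that it provides, and put $y_t=a\otimes\nu^{\otimes t}$. We claim that, for this $j$,
$$\operatorname{dist}(y_t,S_t)\le4t\varepsilon\|a\|.\tag{9}$$
This holds for $t=0$. Assume it for $t$. Then
$$\|y_{t+1}-By_{t+1}\|\le\operatorname{dist}(y_t,S_t)+\|(I-\Pi)y_{t+1}\|\le(4t+2)\varepsilon\|a\|,$$
because $\|(I-\Pi)y_{t+1}\|=\|\nu\|^t\operatorname{dist}(a\otimes\nu,U)$. By (6), $\operatorname{dist}(y_{t+1},W)\le(4t+3)\varepsilon\|a\|$.

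Since $W\subseteq\mathcal A\otimes H^{\otimes(t+1)}$, we have $P_Wy_{t+1}=P_W\nu^{\otimes(j+t)}$. By (8), passing from $W$ to $S_{t+1}$ adds an error of at most $\delta\le\varepsilon\|a\|$. This proves (9).

If $\|\nu\|\ge1-\frac1{4L}$, then $\|\nu\|^T\ge1/2$, and so
$$\|P_{S_T}\nu^{\otimes(j-1+T)}\|=\|P_{S_T}y_T\|\ge\big(\tfrac12-4T\varepsilon\big)\|a\|\ge\delta.\tag{10}$$

**Step 4: the list.** For each $j$, take $KL^3\delta^{-2}$ fresh observations. From the views of each one, compute the matrices $A_i$ of Lemma 6 for $S=S_T$. Put an orthonormal eigenbasis of each $A_i$ into $\mathcal L$, with both signs.

Let $\nu$ be as in the proposition, and take the $j$ of Step 3. By (10) and Lemma 6, each observation independently yields a suitable $u$ with probability at least $\delta^2/(8K)$. All of them fail with probability at most $e^{-L^3/8}$.

In total we used at most $(1+mT)\cdot2nL^{-9}+mKL^3\delta^{-2}\le n/L^4$ observations. Each contributes at most $6Ld$ vectors, so $|\mathcal L|\le n^2$.

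**Step 5: running time.** The space $H^{\otimes m}$ has dimension at most $n$, so $V$, $\mathcal A$ and $U$ are handled explicitly. As in [LL], we store $S_t$ through the matrix $\Gamma_t$ of an orthonormal basis of $S_t$ in the coordinates of $S_{t-1}\otimes H$. This matrix has size at most $rd\times r$.

For $x_0\in H^{\otimes(j-1)}$ and $x_1,\dots,x_t\in H$, the coordinates of $P_{S_t}(x_0\otimes\dots\otimes x_t)$ obey $c_t=\Gamma_t^\top(c_{t-1}\otimes x_t)$. This computes the vectors $\phi$. Likewise, the compression to $S_t$ of a product operator $O_0\otimes\dots\otimes O_t$ obeys $C_t=\Gamma_t^\top(C_{t-1}\otimes O_t)\Gamma_t$.

The entries of the matrices $A_i$ are traces of such compressions. Finally, $BB^\top$ is the compression of $\Pi$ to $S_t\otimes H$, and $\Pi$ is a sum of $d^2$ product operators, one for each matrix unit in the last factor. So every step takes polynomial time. ∎

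## 7. Proof of Theorem 1

Fix two observations $Y,Y'$, condition on their labels, and let $\mu$ be the center of $Y$. Split $Y$ into $L^3$ views. Every observation or view examined in this section has variance at most $L^3$. So, w.o.p., its noise has size at most $L^3$ along any unit vector chosen independently of it.

A *polytope* $Q$ is given by a list of constraints $\langle u,x\rangle\le b_u$ with $\|u\|=1$. Write $Q^{-h}$ for the polytope obtained by lowering every $b_u$ by $h$. We maintain a polytope $Q$, a point $c$ and a radius $R$ such that:

- **(I1)** $\mu\in Q^{-R/16}$;
- **(I2)** every center in $Q$ is within distance $R$ of $c$.

**Initialization.** Let $R=n\Delta$, and let $c$ be a view of $Y$. Take $KL^2$ fresh observations $Y_i$. W.o.p. they include every group. W.o.p. they and $c$ also lie within $L^3\sqrt d\le R/8$ of their centers. Put $u_i=(Y_i-c)/\|Y_i-c\|$ and
$$Q=\{x:\ \langle u_i,x-c\rangle\le R/2\text{ for all }i\}.$$
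Then (I1) holds. If $\|\mu_k-c\|>R$ and $Y_i$ has label $k$, then $\langle u_i,\mu_k-c\rangle\ge\|Y_i-c\|-R/8>3R/4$. This gives (I2).

**One round.** While $R\ge\Delta/2$, put
$$h=\frac R{128L},\qquad R'=\Big(1-\frac1{4L}\Big)R .$$
By (3), $h\ge L^3$.

Take $\lfloor n/L^4\rfloor$ fresh observations and split each into two views. If the first view lies in $Q^{-h}$, accept the observation and output the second view. Otherwise reject it and output a new draw from $\mathcal N(c,2I)$.

W.o.p. this agrees with an idealized procedure that knows the labels. That procedure always rejects groups whose center is outside $Q$, always accepts groups whose center is in $Q^{-2h}$, and treats the other groups as above. Since the two views are independent given the label, its outputs are i.i.d. from a mixture of at most $K+1$ Gaussians of covariance $2I$. By (I2), all centers of this mixture are within $R$ of $c$. Every original center in $Q^{-2h}$ is heavy.

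Apply Proposition 7 after the map $x\mapsto(x-c)/R$, which gives $\sigma^2=2/R^2\le8/\Delta^2$. W.o.p. the resulting list satisfies
$$\mu_k\in Q^{-2h}\ \text{ and }\ \|\mu_k-c\|\ge R'\quad\Longrightarrow\quad\max_{u\in\mathcal L}\langle u,\mu_k-c\rangle>R/2.\tag{11}$$

Now take a fresh view $X$ of $Y$. W.o.p. $|\langle u,X-\mu\rangle|\le h$ for all $u\in\mathcal L$. There are two cases.

*Case A: some $u\in\mathcal L$ has $\langle u,X-c\rangle\ge R/4$.* Set
$$Q'=Q^{-2h}\cap\{x:\langle u,x-c\rangle\ge R/8\},\qquad c'=c+Ru/8.$$
By (I2), any center $\mu_k\in Q'$ satisfies
$$\|\mu_k-c'\|^2\le R^2-\frac{R^2}{32}+\frac{R^2}{64}\le R'^2 .$$

*Case B: there is no such $u$.* Set
$$Q'=Q^{-2h}\cap\{x:\langle u,x-c\rangle\le3R/8\text{ for all }u\in\mathcal L\},\qquad c'=c.$$
By (11), every center in $Q'$ is within $R'$ of $c'$.

So (I2) holds for $(Q',c',R')$ in both cases. The point $\mu$ satisfies the old constraints of $Q'$ with slack at least $R/16-2h=R'/16$. It satisfies the new ones with slack at least $R/8-h\ge R'/16$. So (I1) holds too.

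**Termination.** After at most $4L\log(2n)+1<L^3$ rounds, we have $\Delta/4\le R<\Delta/2$. By (I1), (I2) and the separation, $\mu$ is the only center in $Q$. Declare that $Y'$ has the same label as $Y$ if and only if $Y'\in Q^{-R/32}$. Since $R/32\ge L^3$, this decision is correct w.o.p.

We used at most $KL^2+n/L$ training observations, plus at most $nL^{-50}$ in Section 3. This is fewer than $n-2$. The polytopes have at most $n^3$ constraints, so the running time is polynomial. A union bound over all pairs proves Theorem 1. ∎

**Deterministic labels.** Suppose instead that the labels are fixed and that each group has at least $\beta n/K$ elements, for a known constant $\beta>0$. The distance test of Section 3 does not depend on the labels, so we may assume that $n$ is large and $n\ge K^2L^{100}$.

For a given pair, split every observation into $L^2$ views. Draw $n-2$ indices outside the pair, uniformly with replacement, and return an unused view for each draw. W.o.p. no index is drawn more than $L^2$ times. This simulates i.i.d. training data with variance $L^2$ and weights at least $\beta/(2K)$. Rescale by $1/L$ and apply the test above to one view of each member of the pair. By (2), multiplying $K$ by a constant multiplies $\Delta_*$ by at most a constant. So Theorem 1 holds in this setting, with $C$ depending on $\beta$.

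## 8. Proof of Theorem 2

The hypotheses give $\Delta_*>1$. Hence $\Delta_*^4=d_*\xi^{1/t}$, where $(t,d_*)$ is $(m,d)$ or $(m+1,K^{1/m})$. In both cases $D^{4C}\le d_*\le d$. Extra observations can only help a polynomial, so we may assume $n\ge K^2$.

**The case $t\ge2$.** We use the following result, which is [CV3, Theorem 3.2] with $\lceil p\rceil_{\rm even}=2t$, written in terms of mean squared error.

> Draw $K_0$ independent centers from $\mathcal N(0,\frac{\Delta^2}{d_0}I_{d_0})$, add their opposites, and give all $2K_0$ centers equal weight. Suppose that $t\ge2$, $D\ge2$, $n\ge16D^2$, and
> $$d_0^{\,t-1}D^{1600t}\le K_0\le d_0^{\,t},\qquad\Delta^4\le d_0D^{-800},\qquad n\Delta^{4t}\le K_0^2d_0^{\,t}D^{-800t}.$$
> Then $\mathbb E(P(Y)-x)^2\ge K_0^{-1}(1-17/K_0)$ for every $P$ of degree at most $D$.

We have $d_*^{\,t-1}\le K\le d_*^{\,t}$. Take
$$K_0=K/2,\qquad d_1=\big\lfloor(K_0D^{-1600t})^{1/(t-1)}\big\rfloor,\qquad d_0=\min\{\lceil d_*\rceil,d_1\}.$$
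Then $d_1\ge K^{1/(t-1)}D^{-3202}$, so $d_*D^{-3202}\le d_0\le d$. Since $t-1\le m$ and $K^{1/m}\ge D^{Cm}$, we also have $d_1^{\,t}\ge K$ for large $C$. This gives the first displayed condition. The other two follow from $\Delta^4/d_0\le D^{3202-4C}(K^2/n)^{1/t}$.

Embed the centers in the first $d_0$ coordinates of $\mathbb R^d$. The other coordinates are independent noise, and averaging $P$ over them increases neither its degree nor its error. As $\mathbb Ex^2=1/K_0$, the claimed bound follows.

**The case $t=1$.** Put $d_0=d$, and draw $K$ independent centers from $\mathcal N(0,\frac{\Delta^2}dI_d)$. The bound is due to [EGV2], and we recall their argument with crude constants. By [SW, Theorem 2.2],
$$\mathbb E(P(Y)-x)^2\ge\mathbb Ex^2-\sum_{|\alpha|\le D}\kappa_\alpha^2 .$$
Here $\alpha$ ranges over multisets in $[n]\times[d]$, and $\kappa_\alpha$ is the joint cumulant of $x$ and the entries $\mu_{k(i),j}$, $(i,j)\in\alpha$. The empty multiset contributes $K^{-2}$.

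Given the labels, these entries are centered and jointly Gaussian. By the law of total cumulance, $\kappa_\alpha=0$ unless $|\alpha|=2e$ is even. In that case $\kappa_\alpha$ is $(\Delta^2/d)^e$ times a sum over at most $D^e$ pairings of entries within columns. Each term is the joint cumulant of $x$ and $e$ indicators $\mathbf 1\{k(i)=k(i')\}$.

View these $e+1$ variables as the edges of a multigraph whose $v$ vertices are $1$, $2$ and the rows of $\alpha$. For $e\ge1$, independence makes the cumulant vanish unless the graph is connected with minimum degree at least two. This forces $v\le e+1$.

The expected product over a set $J$ of edges is $K^{-\operatorname{rank}J}$, where the rank is the size of a spanning forest. Rank is subadditive, so the moment–cumulant formula bounds each term by $(e+1)^{e+1}K^{1-v}\le D^{2e}K^{1-v}$. At most $n^{v-2}(D^2d)^e$ multisets with given $(e,v)$ admit a pairing. The nonempty multisets therefore contribute at most
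$$K^{-2}\sum_{e\ge1}e\Big(\frac{D^8\Delta^4}{d\xi}\Big)^e\le K^{-2}.$$
As $\mathbb Ex^2=1/K$, the claimed bound follows.

**Separation.** In both cases, each squared distance between centers has the law of $2\Delta^2\chi^2_{d_0}/d_0$ or of $4\Delta^2\chi^2_{d_0}/d_0$. Since $d_0\ge D^{10}\ge512\log K$, some distance is below $\Delta$ with probability at most $K^2e^{-d_0/16}\le K^{-10}$. ∎

Finally, exact clustering determines $x$. For $t=1$, $x$ is almost surely the indicator that $Y_1$ and $Y_2$ share a label. For $t\ge2$, the mixture is symmetric, so one clusters the data twice, the second time with $Y_2$ replaced by $-Y_2$.
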